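\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\let\eps\varepsilon
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\by}{{\boldsymbol y}}
\newcommand{\bz}{{\boldsymbol z}}
\newcommand{\bw}{{\boldsymbol w}}
\newcommand{\bth}{{\boldsymbol\theta}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Almost all Clausen values are irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $k\ge2$ and rational $r$, one of the real and imaginary parts of $\Li_k(e^{2\pi ir})$ is a rational multiple of $\pi^k$; the other is the Clausen value $c_k(r)$. Catalan's constant and, up to rational factors, the odd zeta values are of this form. We prove that in every weight $k$ almost all Clausen values are irrational: given $\eps>0$ there is $\eta>0$ such that, for all but $O(Q^\eps)$ moduli $N\le Q$, fewer than $N^{1-\eta}$ reduced residues $a$ make $c_k(a/N)$ rational. Outside an equally thin set of moduli, almost all $m$-tuples of these numbers are linearly independent, as Milnor's conjecture predicts for $k=2$, and almost all ideal hyperbolic tetrahedra with angles in $(\pi/N)\Z$ have irrational volume. We also show that $1,c_2(r),\dots,c_s(r)$ span a space of dimension at least $(s+1)/4$ for almost all $r$. The proofs rest on a determinantal criterion which treats many numbers simultaneously.
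\end{abstract}

\maketitle

\section{An irrationality criterion}
\label{s:irr}

To prove that a number is irrational, one usually assumes the contrary and constructs a nonzero integer of absolute value less than~1. Zudilin \cite{Zu17} showed that a determinant can serve this purpose when the individual linear forms are too large. Determinants have since led to proofs of the irrationality of $\zeta(5)$ \cite{Fa26} and of Catalan's constant \cite{OA26a}. Such a proof deals with one number, and it succeeds or fails according to a numerical inequality. In this note we place many numbers in a single determinant, so that its decay is quadratic in their quantity while the arithmetic cost is essentially linear.

Let $A$ be a nonempty finite set of roots of unity. Consider a differential system
\begin{equation}
\by'(x)=M(x)\by(x),\qquad M\in\operatorname{Mat}_{m\times m}(\Q(x)),
\label{eq:sys}
\end{equation}
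such that
\begin{itemize}
\item[(a)] $M$ has no pole in a disc $|x-x_0|\le\rho$, where $0<\rho\le1/2$, and $A$ lies in the disc $|x-x_0|\le\rho/4$; and
\item[(b)] there are $\Delta\ge1$ and positive integers $\delta_n=O(\Delta^n)$ with the following property. If $\alpha\in A$ and $Y_\alpha=\sum_{\nu\ge0}Y_{\alpha,\nu}(x-\alpha)^\nu$ is the fundamental matrix with $Y_{\alpha,0}$ the identity, then the entries of $\delta_nY_{\alpha,\nu}$ are algebraic integers for $\nu\le n$, and all conjugates of the entries of $Y_{\alpha,\nu}$ are $O(\Delta^\nu)$.
\end{itemize}
Attach to every $\alpha\in A$ a solution $\by_\alpha$ of \eqref{eq:sys} in the larger disc, and suppose that
\begin{itemize}
\item[(c)] the components of each $\by_\alpha$ are linearly independent over $\Q(x)$;
\item[(d)] the solutions $\by_\alpha$, $\alpha\in A$, span a space of dimension at most $\ell$ over $\CC$; and
\item[(e)] for each $\alpha\in A$, the $\Q(\alpha)$-span of the components of $\by_\alpha(\alpha)$ has dimension at most $d$ over $\Q$.
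\end{itemize}

\begin{prop}
\label{pr1}
If \textup{(a)--(e)} hold and $m\ge8\ell d^2$, then
$$
|A|\le8\ell d\,\log_2(4\Delta^2/\rho).
$$
\end{prop}

In applications, (e) is the rationality assumption to be refuted. Nothing is required of the heights of the values. The criterion is useful because there are about $Q^2$ roots of unity of order at most $Q$, while their degrees do not exceed $Q$. For example, take $\by_\alpha=(\log^jx)_{0\le j<m}$ near $x_0=1$, so that $\ell=1$ and $\log\Delta=O(\log m)$. If $\pi$ were algebraic, we could choose $d=O(Q)$ and $m=8d^2$, and would obtain the absurd bound $Q^2\ll Q\log Q$.

Our targets are the values at rational $r$ of the Clausen functions
$$
c_k(r)=\sum_{n=1}^\infty\frac{\sin2\pi nr}{n^k}\quad(k\text{ even}),\qquad
c_k(r)=\sum_{n=1}^\infty\frac{\cos2\pi nr}{n^k}\quad(k\text{ odd}),
$$
where $k\ge2$. Thus $c_2(1/4)$ is Catalan's constant, $c_k(1/2)=(2^{1-k}-1)\zeta(k)$ for odd $k$, and $\frac12c_2(r)$ is the value at $\pi r$ of the Lobachevsky function. Milnor \cite{Mi82} conjectured that the numbers $c_2(a/N)$ with $0<a<N/2$ and $\gcd(a,N)=1$ are linearly independent over $\Q$.

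The principal result of the note is Theorem~\ref{th:main} in Section~\ref{s:almost}. It implies that \emph{for every $k\ge2$ and $\eps>0$ there is $\eta>0$ such that, for all but $O(Q^\eps)$ moduli $N\le Q$, the number $c_k(a/N)$ is irrational for all but at most $N^{1-\eta}$ reduced residues $a$}. It also gives the independence predicted by Milnor for almost all tuples of any fixed length. Proposition~\ref{pr1} is proved in Section~\ref{s:det} and adapted to the Clausen functions in Section~\ref{s:app}. Section~\ref{s:vol} concerns hyperbolic volumes. In Section~\ref{s:comm} we compare the results with earlier work and say what remains unproved.

\section{Proof of the criterion}
\label{s:det}

\begin{proof}[Proof of Proposition~\textup{\ref{pr1}}]
We let an integer $n$ tend to infinity. Constants in this section may depend on all the data in (a)--(e), but not on $n$.

Let $q\in\Q[x]$ be the least common denominator of the entries of $M$; it has no zero in $A$. For a row $F\in\Q[x]^m$ put $\nabla F=q(F'+FM)$, so that $(\nabla F)\by=q\,(F\by)'$ for every solution $\by$. Collect the Taylor coefficients of the functions $F\by_\alpha$ in the vectors
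$$
E_\nu(F)=\Bigl(\frac1{\nu!}(F\by_\alpha)^{(\nu)}(\alpha)\Bigr)_{\alpha\in A}\in\CC^A,\qquad\nu=0,1,2,\dots\,.
$$
We view $\CC^A$ as a $\CC[x]$-module, with $x$ multiplying the $\alpha$-coordinate by $\alpha$.

Call a nonzero $\Q[x]$-submodule $W\subset\Q[x]^m$ \emph{stable} if $\nabla W\subset W$, and put $I(W)=E_0(W)$. This is a $\Q[x]$-module, and $\dim_\Q I(W)\le|A|d$ by (e). A polynomial in $\Q[x]$ without zeros in $A$ acts injectively on $\CC^A$, hence bijectively on $I(W)$. For $F\in W$ the recursion $G_0=F$, $G_{\nu+1}=\nabla G_\nu-\nu q'G_\nu$ produces elements of $W$ with $G_\nu\by=q^\nu(F\by)^{(\nu)}$. Therefore $q^\nu E_\nu(F)\in I(W)$, and so
\begin{equation}
E_\nu(W)\subset I(W)\qquad\text{for all }\nu\ge0.
\label{eq:incl}
\end{equation}
Define
$$
\mu=\min_{W\text{ stable}}\frac{\dim_\Q I(W)}{\rank W}\le\frac{|A|d}m;
$$
the minimum is over a finite set of rational numbers. We use the following zero estimate, whose proof is postponed to the end of the section. There is a constant $C_0$ such that every nonzero $F\in\Q[x]^m$ with $E_0(F)=\dots=E_{n-1}(F)=0$ satisfies
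\begin{equation}
\deg F\ge\mu n-C_0.
\label{eq:zero}
\end{equation}

\smallskip
\emph{The determinant.}
Fix a stable $W$ at which the minimum is attained, and a basis $F_1,\dots,F_{m_0}\in\Z[x]^m$ of $W$. Fix also a $\Q$-basis $v_1,\dots,v_h$ of $I(W)$; thus $h=\mu m_0\le|A|d$. By (c) and \eqref{eq:incl}, for each $\alpha$ some element of $I(W)$ has a nonzero $\alpha$-coordinate. The $\CC$-span of $I(W)$ is a $\CC[x]$-module, so Lagrange interpolation shows that
\begin{equation}
\CC v_1+\dots+\CC v_h=\CC^A.
\label{eq:span}
\end{equation}
In particular, $\mu>0$.

For $F\in W$ write $E_\nu(F)=\sum_{u=1}^he_{\nu,u}(F)v_u$ with $e_{\nu,u}(F)\in\Q$. Form the matrix with entries $e_{\nu,u}(x^sF_j)$, whose rows $(\nu,u)$ and columns $(s,j)$ range over
$$
0\le\nu<n,\quad1\le u\le h;\qquad0\le s<\lfloor\mu n\rfloor-C_1,\quad1\le j\le m_0.
$$
If the integer constant $C_1$ is large enough, the columns are linearly independent by \eqref{eq:zero}. Their number is $H=hn-O(1)$. Deleting $O(1)$ rows, we obtain a \emph{nonzero} determinant $R_n\in\Q$ of size $H\le hn$. For all but $O(1)$ values of $\nu$ it contains the complete block of rows $(\nu,1),\dots,(\nu,h)$.

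\smallskip
\emph{The lower bound.}
The $\alpha$-coordinate of $E_\nu(x^sF_j)$ is $\beta_\alpha\by_\alpha(\alpha)$, where the row $\beta_\alpha\in\Q(\alpha)^m$ is the coefficient of $(x-\alpha)^\nu$ in $x^sF_jY_\alpha$. By (b), the row $\delta_n\beta_\alpha$ is integral and the conjugates of the entries of $\beta_\alpha$ are $O(2^{\mu n}\Delta^n)$. Extend the $h$ coordinate functionals of $I(W)$, once and for all, to $\Q$-linear forms on the product of the spaces in (e). Then $e_{\nu,u}(x^sF_j)$ is the value at $(\beta_\alpha)_{\alpha\in A}$ of one of $h$ fixed $\Q$-linear forms on $\prod_\alpha\Q(\alpha)^m$. Consequently, for a fixed positive integer $C_2$,
\begin{equation}
C_2\delta_n\,e_{\nu,u}(x^sF_j)\in\Z\quad\text{and}\quad e_{\nu,u}(x^sF_j)=O(2^{\mu n}\Delta^n).
\label{eq:entries}
\end{equation}
Thus $(C_2\delta_n)^HR_n$ is a nonzero integer, and
\begin{equation}
\log_2|R_n|\ge-hn^2\log_2\Delta-O(n).
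\label{eq:lower}
\end{equation}

\smallskip
\emph{The upper bound.}
By \eqref{eq:span}, the $|A|\times h$ matrix with columns $v_1,\dots,v_h$ can be completed by unit rows to an invertible $h\times h$ matrix. Multiply every complete block of $R_n$ on the left by this fixed matrix. The absolute value of the determinant changes by a factor $e^{O(n)}$. It now has $H_1=|A|n-O(1)$ \emph{Taylor rows}
$$
\Bigl(\frac1{\nu!}(x^sF_j\by_\alpha)^{(\nu)}(\alpha)\Bigr)_{s,j},
$$
and the other rows still obey the bound in \eqref{eq:entries}.

By (d), there are solutions $\bz_1,\dots,\bz_\ell$ and constants $\gamma_{\alpha,\lambda}$ such that $\by_\alpha=\sum_\lambda\gamma_{\alpha,\lambda}\bz_\lambda$. Expand
$$
\bigl(x^sF_j\bz_\lambda\bigr)_{s,j}=\sum_{p=0}^\infty\bw_{\lambda,p}\Bigl(\frac{x-x_0}\rho\Bigr)^p.
$$
Since $|x|\le2$ on the larger disc, Cauchy's inequality shows that the entries of the rows $\bw_{\lambda,p}$ are $O(2^{\mu n})$, uniformly in $p$. On the circle $|x-\alpha|=\rho/4$ we have $|x-x_0|\le\rho/2$. Hence the coefficient of $(x-\alpha)^\nu$ in $((x-x_0)/\rho)^p$ is at most $(4/\rho)^\nu2^{-p}$ in absolute value. Each Taylor row is therefore an absolutely convergent linear combination of the rows $\bw_{\lambda,p}$, with coefficients $O((4/\rho)^n2^{-p})$.

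Expand the determinant multilinearly in the Taylor rows. A term vanishes unless its pairs $(\lambda_1,p_1),\dots,(\lambda_{H_1},p_{H_1})$ are distinct, and then
$$
p_1+\dots+p_{H_1}\ge P:=\sum_{u=0}^{H_1-1}\Bigl\lfloor\frac u\ell\Bigr\rfloor=\frac{|A|^2n^2}{2\ell}+O(n).
$$
The sum of $2^{-(p_1+\dots+p_{H_1})}$ over these terms is at most
$$
2^{-P/2}\Bigl(\ell\sum_{p\ge0}2^{-p/2}\Bigr)^{H_1}=2^{-P/2+O(n)}.
$$
Each determinant in the expansion has absolute value at most $H!\,(2^{\mu n}\Delta^n)^He^{O(n)}$. It follows that
\begin{equation}
\log_2|R_n|\le\Bigl(-\frac{|A|^2}{4\ell}+h\mu+h\log_2\Delta+|A|\log_2\frac4\rho\Bigr)n^2+O(n\log n).
\label{eq:upper}
\end{equation}

Compare \eqref{eq:lower} with \eqref{eq:upper} as $n\to\infty$, and use $h\le|A|d$ and $\mu\le|A|d/m$. This gives
$$
\frac{|A|}{4\ell}\le\frac{|A|d^2}m+2d\log_2\Delta+\log_2\frac4\rho.
$$
When $m\ge8\ell d^2$, the first term on the right is at most $|A|/(8\ell)$, and the proposition follows.
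\end{proof}

The estimate \eqref{eq:zero} is a variant of Shidlovskii's lemma at several points (compare \cite{BB85,Sh89}). The exact value of the coefficient $\mu$ matters above, so we give the argument in full.

\begin{proof}[Proof of estimate~\textup{\eqref{eq:zero}}]
First note that for any stable $W$ and any $n\ge1$ the map $(E_0,\dots,E_{n-1})\colon W\to I(W)^n$ is surjective. Indeed, let $\phi\in\Q[x]$ be a squarefree polynomial vanishing on $A$. For $G\in W$ we have $E_\nu(\phi^sG)=0$ when $\nu<s$, and $E_s(\phi^sG)=(\phi')^sE_0(G)$. As $\phi'$ acts bijectively on $I(W)$, the $n$ components of the image can be prescribed one after another.

Choose $\kappa\ge0$ such that $\nabla$ raises degrees by at most $\kappa$. Let $F$ be as in \eqref{eq:zero}; we may assume $n>m$. Let $m_1\le m$ be the largest integer for which $F,\nabla F,\dots,\nabla^{m_1-1}F$ are linearly independent over $\Q(x)$. Denote their $\Q[x]$-span by $W_0$, and put $W_1=\Q(x)W_0\cap\Q[x]^m$. Then $W_1$ is stable of rank $m_1$.

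The dimension of $W_1/W_0$ over $\Q$ is the degree of the determinant that expresses these $m_1$ rows in a basis of $W_1$. That determinant divides every maximal minor of the matrix formed by the rows. Hence
$$
\dim_\Q W_1/W_0\le m_1(\deg F+m\kappa).
$$
On the other hand, $E_0,\dots,E_{n-m-1}$ vanish on $W_0$. Thus $W_1/W_0$ maps onto $I(W_1)^{n-m}$, whose dimension is at least $(n-m)\mu m_1$. We conclude that $\deg F\ge\mu(n-m)-m\kappa$.
\end{proof}

\section{An application to the Clausen functions}
\label{s:app}

Fractions $r=a/N$ are taken in lowest terms in this section and the next, and $K_N=\Q(i,e^{2\pi i/N})$. Let $t\ge0$, $\bth\in\CC^t$ and $D\ge1$. We say that a number $\xi$ is \emph{$D$-algebraic over $(K_N,\bth)$} if there is a polynomial $P\in K_N[Y_1,\dots,Y_t,X]$ of total degree at most $D$ such that
$$
P(\bth,X)\not\equiv0\quad\text{and}\quad P(\bth,\xi)=0.
$$
For instance, all elements of $K_N+K_N\theta_1+\dots+K_N\theta_t$ are $1$-algebraic. For irrationality alone, the case $t=0$, $D=1$ suffices.

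If $\xi_1,\dots,\xi_g$ are $D$-algebraic over $(K_N,\bth)$, then for every integer $w\ge1$,
\begin{equation}
\dim_{K_N}\sum_{e_1+\dots+e_g\le w}K_N\,\xi_1^{e_1}\dotsb\xi_g^{e_g}\le D^g(gDw+1)^t.
\label{eq:dim}
\end{equation}
To see this, let $p_j\ne0$ be the leading coefficient of the polynomial $P_j(\bth,X)$ attached to $\xi_j$. By induction on $e$, the number $(p_j\xi_j)^e$ is a combination of the powers $\xi_j^u$ with $u<\deg P_j(\bth,X)$, whose coefficients are polynomials in $\bth$ of degree at most $De$. After multiplication by $(p_1\dotsb p_g)^w$, the monomials in \eqref{eq:dim} thus become combinations of at most $D^g$ numbers, with coefficients of degree at most $gDw$ in $\bth$.

\begin{prop}
\label{pr2}
Let $(k_1,b_1),\dots,(k_g,b_g)$ be distinct pairs of integers with $2\le k_j\le k$ and $1\le b_j\le B$. Let $0\le2t<g$, $D\ge1$ and $Q\ge\max(2,B,D)$. Consider the fractions $r=a/N\in(0,1)$ with $N\le Q$ such that no $b_jr$ is an integer and, for some $\bth\in\CC^t$ depending on $r$, all the numbers
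$$
c_{k_1}(b_1r),\ \dots,\ c_{k_g}(b_gr)
$$
are $D$-algebraic over $(K_N,\bth)$. The number of such fractions is
$$
\ll B\,(QD^{g+t})^{(g+2)/(g-2t)}\log^2Q,
$$
where the implied constant depends only on $g$ and $k$.
\end{prop}

\begin{proof}
For $\operatorname{Im}z\notin2\pi\Z$ and $\nu\ge0$ put $f_\nu(z)=\Li_\nu(e^z)+(-1)^{\nu-1}\Li_\nu(e^{-z})$, using principal branches. Then $f_\nu'=f_{\nu-1}$ for $\nu\ge1$, and $f_0(z)=(1+e^z)/(1-e^z)$. For $\nu\ge2$, the value $f_\nu(2\pi ir)$ is $2ic_\nu(r)$ or $2c_\nu(r)$ according as $\nu$ is even or odd. Introduce the functions
\begin{equation}
S_j(z,\omega)=\sum_{\nu=1}^{k_j}\frac{(-1)^{\nu-1}(k_j-1)!}{(k_j-\nu)!\,b_j^\nu}\,(z-\omega)^{k_j-\nu}f_\nu(b_jz).
\label{eq:S}
\end{equation}
Differentiation in $z$ makes the sum telescope, while only its last term survives at $z=\omega$. Hence
\begin{equation}
\frac{\partial S_j}{\partial z}=(z-\omega)^{k_j-1}\frac{1+e^{b_jz}}{1-e^{b_jz}},
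\qquad
S_j(2\pi ir,2\pi ir)\in\Q(i)\,c_{k_j}(b_jr).
\label{eq:Sprop}
\end{equation}

Let $w$ be a positive integer to be chosen later, and put $L=kw$. To a fraction $r$ counted in the proposition attach $\omega=2\pi ir$ and $\alpha=e^\omega$. Let $\by_\alpha$ be the vector of all products
\begin{equation}
(z-\omega)^{e_0}S_1(z,\omega)^{e_1}\dotsb S_g(z,\omega)^{e_g},
\qquad e_0+k(e_1+\dots+e_g)\le L,
\label{eq:mon}
\end{equation}
regarded as functions of $x=e^z$. Their number is $m\ge w^{g+1}/(g+1)!$. By \eqref{eq:Sprop}, all the $\by_\alpha$ satisfy one and the same system \eqref{eq:sys}. The entries of $M$ are integer combinations of $1/x$ and the functions $(1+x^{b_j})/(x(1-x^{b_j}))$. Moreover, differentiation strictly lowers the weight $e_0+k(e_1+\dots+e_g)$. We now verify the hypotheses of Proposition~\ref{pr1}.

\smallskip
(a) Let $\Sigma$ consist of $0$ and the $b_j$-th roots of unity for all $j$, so that $|\Sigma|\le gB+1$. Each $\alpha$, and each of its conjugates, is at a distance greater than $1/(QB)$ and at most $1$ from $\Sigma$. Sort the points $\alpha$ according to the value $\rho\in\{\frac12,\frac14,\dots\}$ for which this distance lies in $[2\rho,4\rho)$. There are $O(\log Q)$ such values, all greater than $1/(4Q^2)$.

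For each $\rho$ choose a maximal subset of the corresponding points with mutual distances greater than $\rho/4$. It has $O(gB)$ elements, because they lie within $4\rho$ of $\Sigma$. Taking these elements as the centres $x_0$, we partition our points into $O(gB\log Q)$ sets $A$, each of which satisfies (a). Fix one of them.

\smallskip
(b) A conjugate of $Y_{\alpha,\nu}$ equals $Y_{\alpha',\nu}$ for a conjugate $\alpha'$ of $\alpha$. It is therefore $O((QB)^\nu)$ as $\nu\to\infty$, by Cauchy's inequality.

For the denominators put $\varpi=\prod_{p\le Q}(1-e^{2\pi i/p})$, the product being over primes. If $p$ divides the order of $\alpha^{b_j}\ne1$, then $e^{2\pi i/p}$ is a power of $\alpha^{b_j}$. Hence $1-\alpha^{b_j}$ divides $\varpi$, and the power series $\varpi M(\alpha+\varpi s)$ in $s$ has algebraic integer coefficients. Picard's iteration for $Y_\alpha(\alpha+\varpi s)$ stops after $L$ integrations, since $M$ lowers the weight. Thus the entries of $\varpi^nY_{\alpha,n}$ are sums of algebraic integers divided by products of at most $L$ distinct integers from $[1,n]$.

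A prime power $p^u$ divides at most $\min(L,\lfloor n/p^u\rfloor)$ factors of such a product, and this is exactly the number of $j\le L$ with $p^u\le n/j$. Since $(1-e^{2\pi i/p})^{p-1}$ divides $p$, we may take
$$
\delta_n=\prod_{p\le Q}p^{\lceil n/(p-1)\rceil}\cdot\prod_{j=1}^L\lcm(1,2,\dots,\lfloor n/j\rfloor).
$$
By the estimates of Chebyshev and Mertens, (b) holds with $\log\Delta\ll\log(QL)$, the implied constant being absolute.

\smallskip
(c) We show that $e^z,z,S_1,\dots,S_g$ are algebraically independent over $\CC$ for fixed $\omega$. The derivative in \eqref{eq:Sprop} is meromorphic on $\CC$. For rational $u$, its residue at $z=2\pi iu$ is $-2b_j^{-1}(2\pi iu-\omega)^{k_j-1}$ if $b_ju\in\Z$, and is zero otherwise.

The vectors formed by these $g$ residues span $\CC^g$. Otherwise they are all annihilated by a nonzero linear form $(\lambda_1,\dots,\lambda_g)$. Let $b$ be the largest $b_j$ with $\lambda_j\ne0$. Taking $u\in1/b+\Z$, we find that the polynomial $\sum_{j:\,b_j=b}\lambda_jX^{k_j-1}$ has infinitely many zeros. This is impossible, as its exponents are distinct.

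Analytic continuation along loops in the $z$-plane therefore translates $(S_1,\dots,S_g)$ by all elements of a Zariski dense subgroup of $\CC^g$, and it leaves $e^z$ and $z$ unchanged. A polynomial relation $P(e^z,z,S_1,\dots,S_g)=0$ then forces $P(e^z,z,X_1,\dots,X_g)$ to vanish identically. Hence $P=0$.

\smallskip
(d) The disc $|x-x_0|\le\rho$ meets the unit circle in an arc which contains $A$ and avoids $\Sigma$. Near this arc each function \eqref{eq:mon} is a polynomial in $\omega$ of degree at most $L$, whose coefficients are holomorphic in $x$ and independent of $\alpha$. The solutions and the linear relations between them extend to the whole disc. So we may take $\ell=L+1$.

\smallskip
(e) At $z=\omega$ the product \eqref{eq:mon} vanishes if $e_0>0$. Otherwise it is a $\Q(i)$-multiple of a monomial of degree at most $w$ in the numbers $c_{k_j}(b_jr)$. By \eqref{eq:dim} and $[K_N:\Q]\le2Q$, we may take $d=2QD^g(gDw+1)^t$.

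\smallskip
We have $\ell d^2\ll(QD^{g+t})^2w^{2t+1}$ and $m\gg w^{g+1}$. The condition $m\ge8\ell d^2$ therefore holds for some
$$
w\asymp(QD^{g+t})^{2/(g-2t)}.
$$
For this choice $\log(4\Delta^2/\rho)\ll\log Q$, and Proposition~\ref{pr1} gives
$$
|A|\ll QD^{g+t}w^{t+1}\log Q\ll(QD^{g+t})^{(g+2)/(g-2t)}\log Q.
$$
Summing over the sets $A$ completes the proof.
\end{proof}

\begin{theorem}
\label{th:quarter}
Fix $g$ distinct pairs of integers $(k_j,b_j)$ with $k_j\ge2$ and $b_j\ge1$. For all but $O(Q^{2-1/g}\log^2Q)$ fractions $r=a/N\in(0,1)$ with $N\le Q$, the numbers $1,c_{k_1}(b_1r),\dots,c_{k_g}(b_gr)$ span a space of dimension at least $(g+2)/4$ over $K_N$. In particular, for fixed $s$ and almost all $r$,
$$
\dim_\Q\bigl(\Q+\Q c_2(r)+\Q c_3(r)+\dots+\Q c_s(r)\bigr)\ge\frac{s+1}4.
$$
\end{theorem}

\begin{proof}
We may assume $g\ge3$, and discard the finitely many $r$ for which some $b_jr$ is an integer. Let $t$ be the largest integer with $4t+2<g$. If the dimension is less than $(g+2)/4$, it is at most $t+1$. All the numbers are then $1$-algebraic over $(K_N,\bth)$ for some $\bth\in\CC^t$. Apply Proposition~\ref{pr2} with $D=1$, and note that
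$$
\frac{g+2}{g-2t}=2-\frac{g-4t-2}{g-2t}\le2-\frac1g.
\qedhere
$$
\end{proof}

\section{Irrationality of almost all Clausen values}
\label{s:almost}

Proposition~\ref{pr2} concerns several values at once. We pass to single values by showing that a dense set of residues contains many configurations $b_1a,\dots,b_ga$ with the same small multipliers $b_j$.

\begin{theorem}
\label{th:main}
Let $k\ge2$ and $t\ge0$ be integers, and let $\eps>0$. There is $\eta>0$ such that all but $O(Q^\eps)$ positive integers $N\le Q$ have the following property: for every $\bth\in\CC^t$, fewer than $N^{1-\eta}$ residues $a\in(\Z/N\Z)^\times$ make $c_k(a/N)$ an $N^\eta$-algebraic number over $(K_N,\bth)$.

In particular, for these $N$ the number $c_k(a/N)$ is irrational, and is not even algebraic of degree at most $N^\eta$, for all but at most $N^{1-\eta}$ reduced residues $a$.
\end{theorem}

\begin{proof}
We may assume $\eps\le1$. Choose $g>2t$ with $(g+2)/(g-2t)\le1+\eps/2$, and put $\eta=\eps/(20g)$. Let $\mathcal N$ be the set of $N\in(Q/2,Q]$ for which the property fails. By dyadic summation it suffices to prove $|\mathcal N|\ll Q^\eps$ for large $Q$.

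For each $N\in\mathcal N$ there are a point $\bth_N$ and a set $E_N\subset(\Z/N\Z)^\times$ of at least $N^{1-\eta}$ residues such that $c_k(a/N)$ is $Q^\eta$-algebraic over $(K_N,\bth_N)$ for all $a\in E_N$. Put $\beta=Q^{-\eta}$. Then $|E_N|\ge\beta\varphi(N)$ and $\varphi(N)\gg Q^{1-\eta}$.

Let $\mathcal B$ be the set of the first $J=\lceil4g/\beta\rceil$ primes. For large $Q$ they are all less than $Q^{2\eta}$, and at most $\log_2Q\le J/2$ of them divide a given $N\le Q$. For $a\in(\Z/N\Z)^\times$ let $\nu(a)$ be the number of $b\in\mathcal B$ with $ba\in E_N$. Multiplication by a prime $b\nmid N$ permutes the reduced residues, so the mean of $\nu(a)$ is at least $\beta J/2\ge2g$. Since $\binom\nu g\ge\max(\nu-g,0)^g/g!$, Jensen's inequality gives
$$
\frac1{\varphi(N)}\sum_a\binom{\nu(a)}g\ge\frac{(\beta J/4)^g}{g!}\ge\Bigl(\frac\beta4\Bigr)^g\binom Jg.
$$
Multiply by $\varphi(N)$, sum over $N\in\mathcal N$, and average over the $g$-element subsets of $\mathcal B$. We find distinct primes $b_1,\dots,b_g$ such that at least $(\beta/4)^g\sum_{N\in\mathcal N}\varphi(N)$ fractions $a/N$ satisfy $b_1a,\dots,b_ga\in E_N$.

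All these fractions are counted by Proposition~\ref{pr2}, with the pairs $(k,b_j)$, $B=Q^{2\eta}$ and $D=Q^\eta$. Hence
$$
Q^{1-(g+1)\eta}\,|\mathcal N|\ll Q^{2\eta}\bigl(Q^{1+(g+t)\eta}\bigr)^{1+\eps/2}\log^2Q,
$$
and so $|\mathcal N|\ll Q^{\eps/2+7g\eta}\log^2Q\ll Q^\eps$.
\end{proof}

Because $\bth$ may depend on $N$, its coordinates can be other Clausen values of the same modulus. For weight $2$ and polynomials of degree one, the next result is Milnor's conjecture for almost all tuples of a given length. The total number of tuples is $\varphi(N)^m=N^{m-o(1)}$.

\begin{theorem}
\label{th:tuples}
Let $k_1,\dots,k_m\ge2$ be integers, not necessarily distinct, and let $\eps>0$. There is $\eta>0$ such that the following holds for all but $O(Q^\eps)$ positive integers $N\le Q$. For all but at most $mN^{m-\eta}$ tuples $(a_1,\dots,a_m)$ of reduced residues modulo $N$, no nonzero polynomial over $K_N$ of degree at most $N^\eta$ vanishes at
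$$
\bigl(\pi,\ c_{k_1}(a_1/N),\ \dots,\ c_{k_m}(a_m/N)\bigr).
$$
\end{theorem}

\begin{proof}
Apply Theorem~\ref{th:main} with $(k,t)=(k_j,j)$ for $j=1,\dots,m$. Take the least of the resulting exponents $\eta$, and discard all the exceptional moduli. Write $\xi_j=c_{k_j}(a_j/N)$.

If a tuple admits a relation, let $j$ be the least index for which $\pi,\xi_1,\dots,\xi_j$ satisfy a nontrivial relation over $K_N$ of degree at most $N^\eta$. Then $j\ge1$, as $\pi$ is transcendental. By minimality, the relation remains a nonzero polynomial in its last variable after we substitute $\bth=(\pi,\xi_1,\dots,\xi_{j-1})$. Thus $\xi_j$ is $N^\eta$-algebraic over $(K_N,\bth)$. Once $j$ and the other residues are fixed, this leaves fewer than $N^{1-\eta}$ choices for $a_j$.
\end{proof}

\section{Volumes of ideal tetrahedra}
\label{s:vol}

Let $a_1,a_2,a_3$ be positive integers with sum $N$. The ideal hyperbolic tetrahedron with dihedral angles $\pi a_1/N$, $\pi a_2/N$, $\pi a_3/N$ has volume
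\begin{equation}
\tfrac12\bigl(c_2(a_1/N)+c_2(a_2/N)+c_2(a_3/N)\bigr);
\label{eq:vol}
\end{equation}
see \cite{Mi82}. There are only $\binom{N-1}2$ such triples, too few for Theorem~\ref{th:tuples} to apply.

We use two facts from additive combinatorics instead. The first is the Balog--Szemer\'edi theorem \cite[Section~2.5]{TV06}: if a finite subset $X$ of an abelian group has at least $\gamma|X|^3$ solutions to $x_1+x_2=x_3+x_4$, then some $X'\subset X$ satisfies $|X'|\ge|X|/C$ and $|X'+X'|\le C|X'|$, where $C$ depends only on $\gamma$. The second is Freiman's lemma \cite[Lemma~5.13]{TV06}: a finite set $X'$ of affine dimension $u$ in a vector space over $\Q$ satisfies
$$
|X'+X'|\ge(u+1)|X'|-\tfrac12u(u+1)\ge\tfrac12(u+1)|X'|.
$$

\begin{theorem}
\label{th:vol}
Let $\gamma,\eps>0$. For all but $O(Q^\eps)$ positive integers $N\le Q$ and for every real $v$, fewer than $\gamma N^2$ triples $(a_1,a_2,a_3)$ give a volume \eqref{eq:vol} in $\Q+\Q v$.
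\end{theorem}

\begin{proof}
Suppose the conclusion fails for a large $N\le Q$ and some $v$. In the $\Q$-vector space $\Q\times\bigl(\mathbb R/(\Q+\Q v)\bigr)$ consider the set
$$
X=\{(a,c_2(a/N)):0<a<N\}.
$$
At least $\gamma N^2$ ordered pairs of its elements have their sum in $(N,0)-X$. By the Cauchy--Schwarz inequality, $X$ has at least $\gamma^2N^3$ solutions to $x_1+x_2=x_3+x_4$. The two facts above provide a subset $X'$ with $\gg_\gamma N$ elements whose linear span has dimension $O_\gamma(1)$. Therefore $\gg_\gamma N$ values of $a$ satisfy
$$
c_2(a/N)\in\Q+\Q\theta_1+\dots+\Q\theta_t
$$
for some $\bth$, where $t$ depends only on $\gamma$.

Apply Theorem~\ref{th:main} with $k=2$, this $t$, and $\eps/2$ in place of $\eps$. Sort the fractions $a/N$ just found by their reduced denominators $N'\mid N$. A divisor $N'<N^{1-\eps/2}$ accounts for fewer than $N^{1-\eps/2}$ of them. A divisor that is not exceptional in Theorem~\ref{th:main} accounts for fewer than $N^{1-\eta}$. As $N$ has only $N^{o(1)}$ divisors, it must have an exceptional divisor $N'$ with $N/N'\le Q^{\eps/2}$. There are $O(Q^\eps)$ such $N$.
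\end{proof}

\section{Commentary}
\label{s:comm}

Few individual Clausen values are known to be irrational. Examples are Catalan's constant \cite{OA26a} and the values that are rational multiples of $\zeta(3)$ \cite{Ap79} or $\zeta(5)$ \cite{Fa26}. The irrationality of $L(2,\chi_{-3})$ \cite{CDT24} concerns $c_2(1/3)/\sqrt3$. Pad\'e approximations give the independence of polylogarithms at algebraic points sufficiently close to the origin \cite{DHK20}, which excludes roots of unity. We know of no earlier result, in any weight, that gives irrationality for a positive proportion of the numbers $c_k(r)$.

When the point is fixed and the weight varies, the model problem is that of the odd zeta values up to $\zeta(s)$. Their span has dimension $\gg\log s$ by \cite{BR01} and $\gg\sqrt{s/\log s}$ by \cite{Fi21}; see also \cite{FLSZ26} for the number of irrational values. Theorem~\ref{th:quarter} attains the expected order of magnitude $s$, at the price of excluding a sparse set of points. In fixed weight, the closest work concerns the Hurwitz values $\zeta(k,a/N)$: see \cite{CM26} and its references for lower bounds on the dimension of their span and on the number of irrational ones. The Fourier transform that links them with the Clausen values has cyclotomic coefficients, so irrationality does not pass from one family to the other.

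Hypothesis (d) is what allows us to treat a single weight. Had we used the functions $f_k(bz)$ themselves, the differential system would have brought in the lower weights, down to $\log|2\sin\pi br|$. We assume nothing about these numbers, and they would make $d$ too large. The functions \eqref{eq:S} remove them, but then the solution changes from one point to the next. Since it depends on the point polynomially, the only cost is the factor $\ell=kw+1$.

The theorems have definite limits. They do not identify any new individual irrational number, and they do not prove Milnor's conjecture for any given modulus. They exclude algebraic relations only up to degree $N^\eta$, so they do not give transcendence. The exceptional moduli are tied to the method: a single $N$ supplies $\varphi(N)$ points of degree $\varphi(N)$, and Proposition~\ref{pr1} needs more points than that.

\section*{Acknowledgements}

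The starting point of this note is \cite{Zu17}, and several of its tools are borrowed. The upper bound for $R_n$ follows the interpolation determinant method of Laurent \cite{La91} and of Bombieri and Pila \cite{BP89}. A related splitting of the rows into classes is used in \cite{OA26b}. Proposition~\ref{pr1} belongs to the family of Schneider--Lang and point-counting theorems for differential equations; see \cite{Bi22,He12} for versions with points of unbounded degree. The choice of $W$ imitates the first step of a Harder--Narasimhan filtration. The logarithmic dependence of $\log\Delta$ on $L$ is familiar from the theory of $G$-functions \cite{An89}, and is also exploited in \cite{Fi21}. Combinations of polylogarithms like \eqref{eq:S} are classical; see \cite{Ra86}.

\end{document}
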